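\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newenvironment{pfof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\bj}{{\mathbf j}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\fh}{{\mathfrak h}}
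\newcommand{\eps}{{\epsilon}}

\title{Generic points for horocycle flows on \\ abelian covers of cusped hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterise the generic points of the horocycle flow on $\Z^d$-covers of noncompact hyperbolic surfaces of finite area, for all ergodic invariant Radon measures. As an application, we determine the covers on which the equidistribution theorem of Dani and Smillie remains true: it holds on $\C\setminus\Z$ and fails on the homology cover of the thrice-punctured sphere.
\end{abstract}

\tableofcontents

\section{Introduction}

Horocycle flows are among the few systems for which one can hope to describe the distribution of every orbit. On a compact hyperbolic surface, all horocycles are equidistributed~\cite{Furstenberg}. On a surface of finite area, Dani \& Smillie~\cite{DaniSmillie} showed that the periodic horocycles are the only exceptions. There are ratio versions of this theorem for geometrically finite surfaces of infinite area~\cite{Burger,Schapira}.

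The basic geometrically infinite examples are the $\Z^d$-covers. Their ergodic invariant Radon measures were constructed and classified in~\cite{BL,Sarig} when the base is compact, and by Ledrappier \& Sarig~\cite{LS07} when it has cusps. Sarig \& Schapira~\cite{SS} posed the problem of describing the generic points of such measures and solved it for a compact base: the answer depends only on the asymptotic cycle of the geodesic ray. (For related results, see~\cite{CR,DolgopyatSarig}.) In the presence of cusps, the winding of geodesics has Cauchy tails~\cite{AD99,GL}. Ledrappier \& Sarig~\cite{LS08} described the ergodic integrals of almost every horocycle in this setting, and Pan~\cite{Pan} proved local mixing. These results rest on a local limit theorem for windings of size $O(T)$ at time $T$, whereas an individual geodesic can wind as much as $e^{T/2}$. To our knowledge, the generic points have not been determined for any such cover.

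In this paper, we solve the problem for all $\Z^d$-covers of cusped surfaces. In general, the asymptotic cycle no longer decides the matter, and the answer depends on the linear relations between the cusps.

Let $M_0=\Gamma_0\backslash\HH$, where $\Gamma_0\subset{\rm PSL}_2(\R)$ is a torsion-free nonuniform lattice. Let $\psi:\Gamma_0\to\Z^d$ be a surjective homomorphism with kernel $\Gamma$, and set $M=\Gamma\backslash\HH$. Write $g_t$ and $h_s$ for the geodesic and stable horocycle flows on $X=T^1M$. A vector $x\in X$ is \emph{generic} for a Radon measure $m\neq0$ if
\[
\lim_{S\to\infty}\frac{\int_0^S f(h_sx)\,ds}{\int_0^S f_0(h_sx)\,ds}=\frac{m(f)}{m(f_0)}
\quad\text{for all $f,f_0\in C_c(X)$ with $m(f_0)\neq0$.}
\]
We call $x$ \emph{cuspidal} if its lifts point to parabolic fixed points of $\Gamma_0$. The horocycle of $x$ is then a circle or a properly embedded line, so only noncuspidal vectors are of interest. The \emph{cusp classes} are the images under $\psi$ of the generators of the maximal parabolic subgroups of $\Gamma_0$, and the \emph{cusp lines} are the lines in $\R^d$ spanned by nonzero cusp classes.

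We describe the results through two classes of examples. The proofs are completed in Sections~\ref{sec:generic} and~\ref{sec:app}.

\begin{example}
The map $z\mapsto e^{2\pi iz}$ makes $\C\setminus\Z$ a $\Z$-cover of the thrice-punctured sphere, with one cusp line. The homology cover of the thrice-punctured sphere has $d=2$ and three cusp lines. In both cases the cusp classes span $\R^d$, so by~\cite{LS07} the volume is the only ergodic invariant Radon measure (up to scaling) not carried by a cuspidal horocycle. Nevertheless, the two surfaces behave differently.

\begin{thm} \label{thm:DS}
Every noncuspidal vector is generic for the volume if and only if the cusp classes span $\R^d$ and there are exactly $d$ cusp lines.
\end{thm}
\end{example}

\begin{example}
For an arbitrary cover, choose a splitting $\Z^d=\Z^p\times\Z^q$ such that the cusp classes span $\R^p\times\{0\}$. We write $k=(\xi,\zeta)$ accordingly, and set $\langle u,k\rangle=u\cdot\zeta$ for $u\in\R^q$. By~\cite{LS07}, the ergodic invariant Radon measures not carried by a cuspidal horocycle form, up to scaling, a family $m_u$, $u\in\R^q$, where $m_u(kA)=e^{\langle u,k\rangle}m_u(A)$ for each deck transformation $k$. The volume is $m_0$. Fix $o\in\HH$, and let $\alpha(u)$ be the abscissa of convergence of
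\[
\sum_{\gamma\in\Gamma_0}e^{-s\,d(o,\gamma o)-\langle u,\psi(\gamma)\rangle}.
\]
The function $\alpha$ is analytic, even and strictly convex (Lemma~\ref{lem:H2}).

The $\Z^q$-component of $\psi$ is represented by a compactly supported closed $1$-form $\vartheta$ on $M_0$. Let $M'=M/\Z^q$ and define
\[
\zeta_T(x)=\int_0^T\vartheta(g_tx)\,dt, \qquad D_T(x)=T-d_{M'}(x,g_Tx),
\]
where the distance is taken between footpoints. The \emph{excess} $D_T$ is the time that the geodesic has wasted in $M'$.

\begin{thm} \label{thm:main}
Let $x$ denote a noncuspidal vector.
\begin{itemize}
\item[(a)] If $x$ is generic for a Radon measure, then this measure is a multiple of some $m_u$, and
\begin{equation} \label{eq:cycle}
\lim_{T\to\infty}\zeta_T(x)/D_T(x)=\nabla\alpha(u).
\end{equation}
\item[(b)] If~\eqref{eq:cycle} holds with $u\neq0$, then $x$ is generic for $m_u$.
\item[(c)] If there are exactly $p$ cusp lines, then (b) also holds for $u=0$. If there are more, then some $x$ satisfying~\eqref{eq:cycle} with $u=0$ is not generic for any measure.
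\item[(d)] On every cover, $x$ is generic for $m_0$ if and only if its geodesic ray satisfies condition {\rm(G)} of Subsection~\ref{sec:G}.
\end{itemize}
\end{thm}

Roughly speaking, (G) says that the relation $1+|\zeta_T|=o(D_T)$ survives most changes to the most recent cusp excursion. It is not needed when $p\le1$, and in particular for $\Z$-covers.
\end{example}

\begin{rmk}
If $p=0$, then $D_T$ can be replaced by $T$ in~\eqref{eq:cycle} (see the proof of Lemma~\ref{lem:cycle}), which gives the criterion of~\cite{SS}. This is false when $p,q\ge1$. Let a geodesic repeatedly make an excursion into a cusp with nonzero class, of duration $L$ with $\sqrt L$ far larger than its whole past, and then follow a closed geodesic of $M_0$ with $\zeta\neq0$ for time $\sqrt L$. Then $\zeta_T/T\to0$, but $\zeta_T/D_T\not\to0$.
\end{rmk}

\begin{rmk}
As in~\cite{BL,Lalley,LS08}, we express orbit integrals through a renewal measure for the pair (time, displacement). In place of Fourier analysis, we use an exchange of patterns, an idea going back to Chung \& Erd\H{o}s~\cite{CE} and Kesten~\cite{Kesten}. A different exchange argument gives the necessity part of~\cite{SS}. Our local large deviation bound isolates the largest jumps, as in~\cite{CD,Doney}. Quantities like $D_T$ are familiar from the study of horocycle orbit closures, see~\cite{FLM}.
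\end{rmk}

Two limitations should be pointed out.
\begin{itemize}
\item[(i)] Condition (G) is less explicit than~\eqref{eq:cycle}, since its weights are values of the orbit counting function of the cover. We estimate this function only on the exponential scale. That is enough for Theorems~\ref{thm:DS} and~\ref{thm:main}(c), and for the sufficient condition in Remark~\ref{rmk:slow}.
\item[(ii)] We obtain neither rates of convergence nor asymptotics for a single orbit integral.
\end{itemize}

Here is the plan of the paper. Section~\ref{sec:abstract} contains an abstract ratio limit theorem for Markov renewal measures. Section~\ref{sec:cf} sets up a continued fraction coding, for which the abstract hypotheses are verified in Section~\ref{sec:verify}. Generic points are characterised in Section~\ref{sec:generic}, and the role of the cusp lines is analysed in Section~\ref{sec:app}. Appendix~\ref{app:transfer} relates renewal measures to orbit integrals.

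\paragraph{Notation}
Both $a\ll b$ and $a=O(b)$ mean that $|a|\le Cb$ for a constant $C$, and $a\approx b$ means $a\ll b\ll a$. The constants $c,C>0$ may change from line to line. For Radon measures $\nu_i$ and $\nu\neq0$, we write $\nu_i\Rightarrow\nu$ if $\nu_i/c_i\to\nu$ vaguely for some $c_i>0$.

\section{Abstract ratio limit theorem for renewal measures}
\label{sec:abstract}

\subsection{Setting and hypotheses}

Let $Z$ be a disjoint union of finitely many compact metric spaces $Z_\sigma$, whose indices $\sigma$ are called \emph{states}. For each \emph{digit} $j\ge1$, we are given a map $z\mapsto zj$ that sends each $Z_\sigma$ into a single $Z_{\sigma j}$, a time $\tau(z,j)>0$, and a displacement $\kappa(z,j)\in\Z^d$ that depends on $z$ only through its state. On $Y=Z\times\R\times\Z^d$, define
\[
(z,t,k)j=(zj,\,t-\tau(z,j),\,k+\kappa(z,j)).
\]
For a finite word of digits $\bj$, of length $|\bj|\ge0$, iteration defines $z\bj$, $y\bj$, $\tau(z,\bj)$ and $\kappa(z,\bj)$. The \emph{renewal measure} of $y\in Y$ is
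\[
\nu_y=\sum_{\bj}\delta_{y\bj}.
\]
The group $\R\times\Z^d$ acts on $Y$ by translation. Set $K_R=Z\times[-R,R]\times\{0\}$.

\begin{description}
\item[(H1) Distortion.] We have $\inf\tau(z,j)>0$, and for $z,z'$ in the same state,
\[
d(z\bj,z'\bj)\le Ce^{-c|\bj|}d(z,z'), \qquad |\tau(z,\bj)-\tau(z',\bj)|\le Cd(z,z').
\]
\item[(H2) Weights.] There is a function $W(z,t,k)=\varphi(z)e^{\alpha t-\langle u,k\rangle}$, with $\varphi>0$ Lipschitz and $\langle u,\cdot\rangle$ linear, such that the numbers $\pi(z,j)=W(yj)/W(y)$ satisfy $\sum_j\pi(z,j)=1$. The Markov operator $Pf(z)=\sum_j\pi(z,j)f(zj)$ has a unique stationary probability $\lambda$, and $\lambda(Z_\sigma)>0$ for all $\sigma$.
\end{description}

A \emph{loop} at $\sigma$ is a nonempty word $\bp$ with $\sigma\bp=\sigma$. By (H1), it has a unique fixed point $z_\bp\in Z_\sigma$. Set $g_\bp=(-\tau(z_\bp,\bp),\kappa(z_\bp,\bp))$.

\begin{description}
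\item[(H3) Joint aperiodicity.] The $g_\bp$ generate a dense subgroup of $\R\times\Z^d$.
\end{description}

Write $\pi(z,\bj)=W(y\bj)/W(y)$. A \emph{pattern} is a nonempty word $U$ together with an initial state $\sigma$. Its frequency is $\mu(U)=\int_{Z_\sigma}\pi(z,U)\,d\lambda(z)>0$. For a word $\bj$ read from a given state, let $n_U(\bj)$ count the positions where the current state is $\sigma$ and the next digits spell $U$. We call $\bj$ \emph{$(U,\eps,b)$-atypical} if
\[
\big|n_U(\bj)-\mu(U)|\bj|\big|\ge\eps|\bj|-b,
\]
and we let $\nu_y^{U,\eps,b}$ be the part of $\nu_y$ that comes from such words.

Now let $\cC_i$, $i\ge1$, be countable families of points of $Y$ such that the measures $\nu_i=\sum_{y\in\cC_i}\nu_y$ are Radon.

\begin{description}
\item[(H4) Atypical words are negligible.] There is $R\ge1$ such that $\nu_i(K_R)>0$ for large $i$ and
\[
\sum_{y\in\cC_i}\nu_y^{U,\eps,b}(A)=o(\nu_i(K_R))
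\]
for all patterns $U$, all $\eps,b>0$ and all compact $A\subset Y$.
\end{description}

\begin{thm} \label{thm:abstract}
Assume {\rm(H1)--(H4)}. Then $\nu_i\Rightarrow\Lambda$, where $\Lambda=W^{-1}(\lambda\times{\rm Haar})$.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:abstract}}

Let $\omega_i=W\nu_i/\nu_i(K_R)$, and let $A^\delta$ denote the closed $\delta$-neighbourhood of $A$.

\begin{lemma} \label{lem:shift}
For all $g\in\R\times\Z^d$, all compact $A\subset Y$ and all $\delta\in(0,1)$,
\begin{equation} \label{eq:shift}
\omega_i(A)\le(1+\delta)\,\omega_i(A^\delta+g)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
The elements $g$ for which~\eqref{eq:shift} holds for all $A$ and $\delta$ form a closed semigroup. By (H3), it is enough to treat $\pm g_\bp$, where $\bp$ is a loop at $\sigma$. Write $g_\bp=(-\ell,\kappa)$ and $\chi=e^{-\alpha\ell-\langle u,\kappa\rangle}$.

Consider the patterns $U=\bp^n$ and $U'=\bp^{n+1}$ at $\sigma$. Replacing an occurrence of $U$ by $U'$ is a bijection from words $\bj$ with a marked occurrence of $U$ to words $\bj'$ with a marked occurrence of $U'$. It changes $n_U$ and $n_{U'}$ by at most a constant $b=b(\bp,n)$. After the marked occurrence, both $Z$-coordinates are within $O(e^{-cn})$ of $z_\bp$. So (H1) gives, uniformly in $y$ and $\bj$,
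\[
d(y\bj',\,y\bj+g_\bp)=O(e^{-cn}), \qquad W(y\bj')/W(y\bj)=\chi\,(1+O(e^{-cn})).
\]
Taking $\bj=U$ and integrating, we obtain $\mu(U')/\mu(U)=\chi\,(1+O(e^{-cn}))$.

Choose $n$ large and then $\eps$ small. If $\bj$ is neither $(U,\eps,b)$-atypical nor $(U',\eps,b)$-atypical, then $n_U(\bj)\ge(\mu(U)-\eps)|\bj|>0$ and $n_{U'}(\bj')\le(\mu(U')+\eps)|\bj|$. Hence
\[
\frac{W(y\bj)}{n_U(\bj)}\le(1+\delta)\frac{W(y\bj')}{n_{U'}(\bj')}.
\]
Sum this over $y\in\cC_i$, over all such $\bj$ with $y\bj\in A$, and over the $n_U(\bj)$ markings. Each $\bj'$ arises at most $n_{U'}(\bj')$ times and satisfies $y\bj'\in A^\delta+g_\bp$. The omitted words contribute $o(1)$ to $\omega_i(A)$ by (H4). This proves~\eqref{eq:shift} for $g_\bp$. For $-g_\bp$, exchange the roles of $U$ and $U'$.
\end{proof}

\begin{pfof}{Theorem~\ref{thm:abstract}}
Any compact set is covered by finitely many translates of $K_{1/2}$, and $\omega_i(K_R)\approx1$. By Lemma~\ref{lem:shift}, the $\omega_i$ are locally bounded and every vague limit point $\omega$ is translation invariant. Thus $\omega=\lambda'\times{\rm Haar}$ for a finite measure $\lambda'\neq0$ on $Z$.

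Appending a digit to a word gives another word, so for $0\le\Phi\in C_c(Y)$,
\[
\omega_i(\Phi)\ge\sum_j\int\pi(z,j)\Phi(yj)\,d\omega_i(y).
\]
Each integrand lies in $C_c(Y)$, so the inequality passes to $\omega$ by Fatou's lemma. Therefore $\lambda'\ge\lambda'P$. These two measures have the same mass, so $\lambda'$ is stationary and hence proportional to $\lambda$. Since $\Lambda(\partial K_R)=0$, the only limit point of $\nu_i/\nu_i(K_R)$ is $\Lambda/\Lambda(K_R)$.
\end{pfof}

\section{Preliminaries on continued fractions}
\label{sec:cf}

We use the cutting sequences of Series~\cite{Series} for an ideal triangulation of $M_0$. Other codings that treat a cusp excursion as one letter appear in~\cite{LS08,Stadlbauer}.

\subsection{The coding}

Lift an ideal triangulation of $M_0$ to $\HH$. Its \emph{vertices} are the parabolic fixed points of $\Gamma_0$.

\begin{defn}
A \emph{flag} $w$ is a vertex $e_\infty$, called the \emph{pivot}, together with a monotone enumeration $(e_j)_{j\in\Z}$ of its neighbours in either direction. Let $I(w)=[e_0,e_\infty]$ be the closed arc of $\partial\HH$ containing $e_1$, and let $I^-(w)=[e_{-2},e_{-1}]$ be the closed arc not containing $e_\infty$.

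For $j\ge1$, the \emph{child} $wj$ is the flag with pivot $e_{j-1}$ and $I(wj)=[e_{j-1},e_j]\subset I(w)$. The \emph{descendants} of $w$ are the flags $w\bj$, including $w$ itself. The \emph{twin} $w^*$ has the same pivot as $w$ and the enumeration $(e_{-3-j})$, so that $I^-(w^*)=I^-(w)$.
\end{defn}

A homeomorphism of the circle carries the triangulation to the Farey tessellation and $w$ to the flag $e_j=j+1$. There $I(w)=[1,\infty]$, $I^-(w)=[-1,0]$, and $s\mapsto1/(s-j)$ maps $wj$ to $w$. The following are therefore standard facts about continued fractions~\cite{Series}.
\begin{itemize}
\item[(F1)] The arcs $I(wj)$ tile $I(w)\setminus\{e_\infty\}$. For each $j$, the flag $w$ is the $j$th child of exactly one flag. The arcs $I^-$ of these flags tile $I^-(w)$, except for one endpoint, to which they converge as $j\to\infty$.
\item[(F2)] Let $s^-\neq s^+$ be points of $\partial\HH$ that are not vertices. The flags with $s^-\in I^-(w)$ and $s^+\in I(w)$ form a single bi-infinite chain, each a child of the previous one. Along the chain, $I(w)$ shrinks to $s^+$ in the future and increases to $\partial\HH\setminus\{s^-\}$ in the past. Every bi-infinite chain arises in this way.
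\end{itemize}

The group $\Gamma_0$ acts freely on flags with finitely many orbits. These orbits are our states. Choose representatives $w_\sigma$ and set $Z_\sigma=I^-(w_\sigma)$, with the metric of a M\"obius chart in which $I(w_\sigma)$ and $I^-(w_\sigma)$ are bounded intervals. For $w=\gamma w_\sigma$, set $o_w=\gamma o$ and $k(w)=\psi(\gamma)$.

We identify $Y$ with the set of $\Gamma$-orbits of pairs $(w,H)$, where $H$ is a horocycle centred in $I^-(w)$. If $w=\gamma w_\sigma$, then $z$ is the centre of $\gamma^{-1}H$ and $k=k(w)$, while $e^t$ is the length of the arc of $H$ that lies over $I(w)$ as seen from the centre. Replacing $w$ by $wj$ defines $y\mapsto yj$, and hence $\tau$ and $\kappa$.

\begin{lemma} \label{lem:H1}
\begin{itemize}
\item[(a)] Hypothesis {\rm(H1)} holds, and $\sum_je^{-\tau(z,j)}=1$.
\item[(b)] For each $\sigma$, there are $r=r_\sigma\ge1$ and a cusp class $v_\sigma$ such that the digits $j$ and $j+r$ lead to the same state and $\kappa(z,j+r)=\kappa(z,j)+v_\sigma$ for $z\in Z_\sigma$.
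\item[(c)] $\tau(z,j)=2\log j+O(1)$. If $w$ and $z$ have the same state, then $d(o_w,o_{w\bj})=\tau(z,\bj)+O(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $H$ has centre $z\in\R$ and Euclidean diameter $\delta$, then its arc over $[a,b]$ has length
\begin{equation} \label{eq:length}
\delta\int_a^b\frac{ds}{(s-z)^2}=\frac{\delta\,|a-b|}{|z-a||z-b|}.
\end{equation}
Since $I(w_\sigma)$ and $I^-(w_\sigma)$ are disjoint, $\tau(\cdot,\bj)$ is uniformly Lipschitz. The identity $\sum_je^{-\tau(z,j)}=1$ follows from (F1). Its first two terms are bounded below, so $\inf\tau>0$. Finally, let $[a,b]=I(w_\sigma\bj)$. The cross ratio $|z-z'||a-b|/(|z-a||z'-b|)$ is comparable to $e^{-\tau(z,\bj)}d(z,z')$ in the chart of $w_\sigma$, and to $d(z\bj,z'\bj)$ in the chart of $w_\sigma\bj$. This gives the contraction.

(b) The stabiliser of the pivot has a generator $\gamma_w$ with $\gamma_we_j=e_{j+r}$. Then $w(j+r)=\gamma_w(wj)$, and we take $v_\sigma=\psi(\gamma_w)$.

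(c) As $\gamma_w$ is parabolic, $|e_j-e_{j-1}|\approx j^{-2}$ in the chart of $w$, which gives the first estimate. Next, normalise so that $H=\R+i$. Then $e^t=|I(w)|$, and compactness of $Z$ gives
\begin{equation} \label{eq:top}
d(o_w,\,s+ie^t)=O(1)\quad\text{for all $s\in I(w)$.}
\end{equation}
Apply this to $w$ and $w\bj$ with the same $s$.
\end{proof}

We say that two flags are \emph{near} if $d(o_w,o_{w'})$ is bounded by a constant depending only on the coding. Their coordinates $t$ and $k$, for a common horocycle, then differ by $O(1)$. The flags $w^*$ and $w1$ are near $w$, and $w(j+1)$ is near $wj$.

\subsection{Words and lattice points}

Define the orbit counting function
\[
N(T,k)=\#\{\gamma\in\Gamma_0:\psi(\gamma)=k,\ d(o,\gamma o)\le T\}.
\]
Note that $N(T,-k)=N(T,k)$ and $N(T,k+k')\le N(T+C|k'|,k)$. The next proof uses a familiar device: multiplication by elements of a fixed finite set (compare~\cite{AMS}).

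\begin{lemma} \label{lem:words}
For all $z$, $\sigma'$, $T$ and $k$, the number of words $\bj$ with $z\bj\in Z_{\sigma'}$, $\tau(z,\bj)\le T$ and $\kappa(z,\bj)=k$ lies between $C^{-1}N(T-C,k)$ and $N(T+C,k)$. In particular, any two states are joined by words of any prescribed displacement.
\end{lemma}

\begin{proof}
Let $z\in Z_\sigma$. For such a word, $w_\sigma\bj=\gamma w_{\sigma'}$ where $\psi(\gamma)=k$, and $\gamma$ determines $\bj$. The upper bound follows from Lemma~\ref{lem:H1}(c).

If $\partial\HH\setminus I^-(w')\subset I(w)$, then $w'$ is a descendant of $w$, as one sees by applying (F2) with $s^-\in I^-(w)$ and $s^+\in I(w')$. Being a nontrivial normal subgroup of a lattice, $\Gamma$ acts minimally on $\partial\HH$. So the interiors of finitely many $\Gamma$-translates of $I(w_\sigma)$ cover the circle, and likewise for $I^-(w_{\sigma'})$. Let $\eps$ be a Lebesgue number for both covers. All but finitely many $\gamma\in\Gamma_0$ map the complement of some arc of length less than $\eps$ into another such arc. For these $\gamma$, there are $f,f'$ in a fixed finite subset of $\Gamma$ such that $f\gamma f'w_{\sigma'}$ is a descendant of $w_\sigma$. After enlarging the finite subset, this holds for all $\gamma$. The map $\gamma\mapsto f\gamma f'$ has bounded multiplicity, preserves $\psi$, and changes $d(o,\gamma o)$ by $O(1)$. This gives the lower bound.
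\end{proof}

\begin{cor} \label{cor:count}
The following hold uniformly in $y=(z,t,k)$.
\begin{itemize}
\item[(a)] For each compact $A\subset Y$, there is $L$ such that $\nu_y(A)\ll N(t+L,k)$. If $A\subset Z\times[C,\infty)\times\{0\}$, then we can take $L=0$.
\item[(b)] For each $L$, there is $R\ge1$ such that $N(t+L,k)\ll\nu_y(K_R)$.
\end{itemize}
\end{cor}

\begin{proof}
Part (a) is immediate from Lemma~\ref{lem:words}. For large $R$, the same lemma gives $N(t+L,k)\ll\nu_y(Z\times[-R,\infty)\times\{0\})$. At each state, fix two loops of zero displacement with different first digits, and let $R$ exceed their times. Suppose that $y\bj\in Z\times(R+n,R+n+1]\times\{0\}$ with $n\ge0$. Appending these loops in all possible orders, until $K_R$ is reached, gives at least $e^{cn}$ extensions of $\bj$. Since $\inf\tau>0$, each extension comes from $O(1)$ such $\bj$. So there are $O(e^{-cn}\nu_y(K_R))$ such words $\bj$. Now sum over $n$.
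\end{proof}

\subsection{The cost of winding}

Let $V\subset\Z^p$ be the finite set of nonzero cusp classes. For a basis $B\subset V$ of $\R^p$, write $\xi=\sum_{v\in B}\xi_v^Bv$ and define
\[
\rho_B(\xi)=\sum_{v\in B}2\log(1+|\xi_v^B|), \qquad \rho(\xi)=\min_B\rho_B(\xi).
\]
For $k=(\xi,\zeta)$, set $\rho(k)=\rho(\xi)$. The \emph{excess} of a point $y=(z,t,k)$ and of a word are
\[
D(y)=t-\rho(k), \qquad D(z,\bj)=\tau(z,\bj)-\rho(\kappa(z,\bj)).
\]

\begin{lemma} \label{lem:rho}
\begin{itemize}
\item[(a)] Let $\xi=\sum_{i=1}^nc_iv_i$ with $v_i\in V$. There is a set $E$ of indices such that $(v_i)_{i\in E}$ is linearly independent and
\[
\rho(\xi)\le\sum_{i\in E}2\log(1+|c_i|)+O(\log(n+2)).
\]
\item[(b)] $\rho(\xi+\xi')\le\rho(\xi)+\rho(\xi')+O(1)$.
\item[(c)] For each $v\in V$, we have $\rho=\min_{B\ni v}\rho_B+O(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Arrange that $|c_1|\ge\dots\ge|c_n|$. Let $E$ consist of those $i$ for which $v_i$ is not in the span of $v_1,\dots,v_{i-1}$, and complete these vectors to a basis $B$. Each $v_l$ is a combination, with bounded coefficients, of the $v_i$ with $i\in E$ and $i\le l$. Hence $|\xi_{v_i}^B|\ll n|c_i|$ for $i\in E$, and the other coordinates vanish.

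(b) Apply (a) to the $2p$ terms in optimal expansions of $\xi$ and $\xi'$.

(c) Take an optimal basis for $\xi$. Among the vectors occurring in the expansion of $v$, replace by $v$ the one for which the coordinate of $\xi$ is smallest in modulus. No coordinate of $\xi$ grows by more than a bounded factor.
\end{proof}

The next lemma says that the winding of a word is paid for by at most $p$ of its digits. It allows us to work on the scale of the excess, however large the winding is.

\begin{lemma} \label{lem:reduce}
Fix $z\in Z$. To each word $\bj$ of length $n$ one can assign a \emph{reduced word} $\bj'$ of length $n$ with the following properties. The two words visit the same states, differ in at most $p$ digits, have the same $\Z^q$-displacement, and satisfy
\[
\tau(z,\bj')\le D(z,\bj)+O(\log(n+2)).
\]
At most $(n+1)^p$ words have a given reduced word and a given displacement.
\end{lemma}

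\begin{proof}
Suppose that the $i$th digit is read in state $\sigma_i$, and write $j_i=j_i'+c_ir_{\sigma_i}$ with $1\le j_i'\le r_{\sigma_i}$. Then $\kappa(z,\bj)=\sum_ic_iv_{\sigma_i}+O(n)$. Apply Lemma~\ref{lem:rho}(a) to the terms with $v_{\sigma_i}\neq0$, and form $\bj'$ by replacing $j_i$ with $j_i'$ for $i\in E$. Using Lemma~\ref{lem:rho}(b) for the $O(n)$ term, and then Lemma~\ref{lem:H1},
\[
\rho(\kappa(z,\bj))-O(\log(n+2))\le\sum_{i\in E}2\log(1+c_i)=\tau(z,\bj)-\tau(z,\bj')+O(1).
\]
Moreover, $\kappa(z,\bj)-\kappa(z,\bj')=\sum_{i\in E}c_iv_{\sigma_i}$. By linear independence, $\bj$ is determined by $\bj'$, $\kappa(z,\bj)$ and $E$.
\end{proof}

\begin{cor} \label{cor:excess}
\begin{itemize}
\item[(a)] $D(z,\bj)\ge c|\bj|-C$ and $D(y)-D(y\bj)\ge D(z,\bj)-C$.
\item[(b)] $N(T,k)=0$ if $T<\rho(k)-C$, and $N(T,k)\ge1$ if $T\ge\rho(k)+C(1+|\zeta|)$.
\item[(c)] For each $\beta>\frac12$, we have $\sum_je^{\beta D(yj)}\ll e^{\beta D(y)}$.
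\end{itemize}
\end{cor}

\begin{proof}
Part (a) follows from Lemmas~\ref{lem:reduce} and~\ref{lem:rho}(b), since $\inf\tau>0$. Together with Lemma~\ref{lem:words}, it gives the first half of (b). For the second half, round the coordinates of $\xi$ in an optimal basis to integers and multiply the corresponding powers of parabolic elements. The product moves $o$ by at most $\rho(k)+O(1)$, and its class differs from $k$ by $O(1+|\zeta|)$.

For (c), let $z\in Z_\sigma$, $v=v_\sigma$ and $r=r_\sigma$. Then
\begin{equation} \label{eq:child}
D(yj)=t-2\log j-\rho(\xi+jv/r)+O(1).
\end{equation}
The case $v=0$ is clear. Otherwise, Lemma~\ref{lem:rho}(c) lets us treat each basis $B\ni v$ separately. Only the $v$-coordinate then depends on $j$, and we use the elementary bound $\sum_{j\ge1}j^{-2\beta}(1+|j-a|)^{-2\beta}\ll(1+|a|)^{-2\beta}$ for $a\in\R$.
\end{proof}

\section{Verification of the hypotheses for abelian covers}
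\label{sec:verify}

Hypothesis (H1) was checked in Lemma~\ref{lem:H1}. We verify (H2) and (H3) in Subsection~\ref{sec:H2}, and prove the estimates behind (H4) in Subsection~\ref{sec:LLD}. Subsection~\ref{sec:converse} contains a partial converse. Throughout, we use that the $\Z^q$-component $\zeta(z,j)$ of $\kappa(z,j)$ is bounded, by Lemma~\ref{lem:H1}(b).

\subsection{Verification of (H2) and (H3)}
\label{sec:H2}

\begin{prop}
Hypothesis {\rm(H3)} holds.
\end{prop}

\begin{proof}
A hyperbolic element $\gamma\in\Gamma$ shifts the chain of flags of its axis. This gives a loop with $g_\bp=(-\ell,0)$, where $\ell$ is the translation length of $\gamma$. The translation lengths of a nonelementary Fuchsian group generate a dense subgroup of $\R$, see~\cite{Dalbo}. Also, every $k\in\Z^d$ is the displacement of a loop, by Lemma~\ref{lem:words}.
\end{proof}

Given (H2), let $\PP_z^n$ be the probability $\pi(z,\cdot)$ on words of length $n$, and let $\E_z^n$ be its expectation.

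\begin{lemma} \label{lem:H2}
\begin{itemize}
\item[(a)] For each $u\in\R^q$, hypothesis {\rm(H2)} holds with $\alpha=\alpha(u)$. The measure $\lambda$ has full support and no atoms. For $u=0$, we have $\alpha=1$ and $\varphi=1$.
\item[(b)] The function $\alpha$ is analytic, even and strictly convex, with $\alpha(u)\ge\max\{1,c|u|\}$. Its gradient is a homeomorphism onto an open set.
\item[(c)] For each $u$, there is $\bar\tau>0$ such that $\tau(z,\bj)/n\to\bar\tau$ and $\zeta(z,\bj)/n\to-\bar\tau\nabla\alpha(u)$ in $\PP_z^n$-probability. For all $U$ and $\eps$, there is $c>0$ such that
\begin{equation} \label{eq:azuma}
\sup_z\PP_z^n\big(\text{$\bj$ is $(U,\eps,b)$-atypical}\big)\ll e^{-cn}\quad\text{for each $b$.}
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $s>\frac12$, consider the transfer operator
\[
\cL_{s,u}f(z)=\sum_je^{-s\tau(z,j)-\langle u,\kappa(z,j)\rangle}f(zj)
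\]
on Lipschitz functions. Its branches contract, its weights are summable with uniformly Lipschitz logarithms, and the finite graph of states is strongly connected. We use the Ruelle--Perron--Frobenius theorem in the following standard form (see~\cite[Chapter~2]{MU}; a periodic graph is handled by passing to a power on each cyclic class). The spectral radius $e^{\cP(s,u)}$ is an algebraically simple isolated eigenvalue with a positive eigenfunction. The function $\cP$ is convex and analytic, and its gradient is minus the stationary mean of $(\tau,\zeta)$ for the normalised operator.

By Lemma~\ref{lem:H1}, $\cP(\cdot,u)$ decreases strictly from $+\infty$ to $-\infty$ on $(\frac12,\infty)$. Its zero is the abscissa of convergence of $\sum_n\cL_{s,u}^n1$, which equals $\alpha(u)$ by Lemma~\ref{lem:words}. Let $\varphi$ be the eigenfunction at $s=\alpha(u)$. Then $1$ is a simple isolated eigenvalue of $P$, so $\lambda$ is unique, and it charges every state by strong connectedness. By (F1), the small arcs $Z_\sigma\bj$ with $|\bj|=n$ tile $Z$ up to a countable set. Hence $\lambda$ has full support, and any atom has mass at most $2(\sup_{z,j}\pi(z,j))^n$, which tends to $0$. For $u=0$, use $\cL_{1,0}1=1$.

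(b) The implicit function theorem shows that $\alpha$ is analytic with $\nabla\alpha=-\bar\zeta/\bar\tau$, where bars denote stationary means. Convexity is inherited from $\cP$. Evenness follows from the symmetry $\gamma\mapsto\gamma^{-1}$, and so $\alpha\ge\alpha(0)=1$. Applying $\pi(z_\bp,\bp)\le1$ to loops whose displacements are $\pm$ the unit vectors of $\Z^q$ gives $\alpha(u)\ge c|u|$. So $\alpha$ is not affine on any line, and by analyticity it is strictly convex. Thus $\nabla\alpha$ is injective, and invariance of domain applies.

(c) Every Lipschitz function $f$ can be written as $f=\lambda(f)+\chi-P\chi$ with $\chi$ Lipschitz. Apply this to the conditional means of $\tau$ and $\zeta$. The centred sums become martingales whose increments have bounded variance, up to an error $O(1)$. This proves the laws of large numbers.

Similarly, let $f(z)=1_{Z_\sigma}(z)\pi(z,U)$. The indicator of an occurrence of $U$ at position $l$, minus the value of $f$ at that position, is a bounded martingale difference along each residue class of $l$ modulo $|U|$. So up to $O(1)$, the quantity $n_U-\mu(U)n$ is a sum of $|U|+1$ martingales with bounded increments. Azuma's inequality gives~\eqref{eq:azuma}.
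\end{proof}

We write $\Lambda_u$ for the measure $\Lambda$ of Theorem~\ref{thm:abstract} corresponding to $u$.

\subsection{Local large deviations}
\label{sec:LLD}

Fix $u$, set $\alpha=\alpha(u)$, and define
\[
\Theta_\eta(y)=\exp\{(\alpha-\eta)D(y)-\langle u,k\rangle\}.
\]
Since $\pi(z,j)\approx j^{-2\alpha}$, there is $\eta_0\in(0,\frac12)$ with $\sup_{z,j}\pi(z,j)e^{\eta_0\tau(z,j)}<1$. For $0\le\eta\le\eta_0$, Lemma~\ref{lem:reduce} gives
\begin{equation} \label{eq:decay}
e^{-(\alpha-\eta)D(z,\bj)-\langle u,\kappa(z,\bj)\rangle}\ll(|\bj|+2)^C\,\pi(z,\bj')e^{\eta\tau(z,\bj')}\ll e^{-c|\bj|}.
\end{equation}

\begin{lemma} \label{lem:upper}
\begin{itemize}
\item[(a)] For all $U$ and $\eps$, there is $\eta\in(0,\eta_0]$ such that, for each $b$ and each compact $A\subset Y$, we have $\nu_y^{U,\eps,b}(A)\ll\Theta_\eta(y)$ uniformly in $y$.
\item[(b)] $N(T,k)\ll e^{2(T-\rho(k))}$.
\end{itemize}
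\end{lemma}

\begin{proof}
Let $D=D(y)$ and suppose that $y\bj\in A$. Then $\kappa(z,\bj)=-k+O(1)$ and $D(z,\bj)=D+O(1)$. By Corollary~\ref{cor:excess}(a), $D\ge-C$ and $|\bj|\ll2+|D|$. So the reduced word satisfies
\[
\tau(z,\bj')\le D+C\log(2+|D|), \qquad \pi(z,\bj')\,e^{\alpha\tau(z,\bj')-\langle u,k\rangle}\approx1,
\]
and it arises from $O((2+|D|)^p)$ such words $\bj$. If $\bj$ is $(U,\eps,b)$-atypical, then $\bj'$ is $(U,\eps,b')$-atypical with $b'=b+p|U|$. Hence
\[
\nu_y^{U,\eps,b}(A)\ll(2+|D|)^Ce^{(\alpha-2\eta)D-\langle u,k\rangle}\sum_n\E_z^n\big[e^{2\eta\tau};\ \text{$(U,\eps,b')$-atypical}\big].
\]
We have $\E_z^ne^{4\eta\tau}\le(\sup_z\E_z^1e^{4\eta\tau})^n$, and the supremum tends to $1$ as $\eta\to0$. By Cauchy--Schwarz and~\eqref{eq:azuma}, the series is bounded for small $\eta$. This proves (a).

The same count with $u=0$ and $\eta=0$, over all words of length $O(2+|D|)$, gives $\nu_y(A)\ll(2+|D|)^Ce^D1_{\{D\ge-C\}}$. Now (b) follows from Corollary~\ref{cor:count}(b).
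\end{proof}

\begin{lemma} \label{lem:lower}
Suppose that $D_i=T_i-\rho(k_i)\to\infty$ and $\zeta_i/D_i\to\nabla\alpha(u)$. Then
\[
\log N(T_i,k_i)\ge\alpha(u)D_i-\langle u,k_i\rangle-o(D_i).
\]
\end{lemma}

\begin{proof}
We drop the index $i$. For small $\delta>0$, choose $u'$ with $\nabla\alpha(u')=\nabla\alpha(u)/(1-\delta)$. Consider the Markov chain associated with $u'$, started at a fixed $z$, and let $n=\lfloor(1-\delta)D/\bar\tau\rfloor$. With probability tending to $1$, all of the first $n$ digits are at most $n^2$. So by Lemma~\ref{lem:H2}(c), with probability at least $\frac12$,
\[
\tau(z,\bj)=(1-\delta)D+o(D), \qquad \zeta(z,\bj)=-\zeta+o(D), \qquad |\kappa(z,\bj)|\ll D^3.
\]
The first two relations determine $\log\pi(z,\bj)$ up to $o(D)$, so there are at least
\[
\exp\{(1-\delta)\alpha(u')D-\langle u',k\rangle-o(D)\}
\]
such words. By Corollary~\ref{cor:excess}(b) and Lemma~\ref{lem:words}, each can be extended to a word of total displacement $-k$ in additional time at most $\rho(k)+o(D)$. The total time is at most $T-\delta D+o(D)$. Now apply the upper bound in Lemma~\ref{lem:words} and let $\delta\to0$.
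\end{proof}

\subsection{A partial converse}
\label{sec:converse}

\begin{lemma} \label{lem:converse}
Let $y_i\in Y$ satisfy $D(y_i)\to\infty$ and $\zeta(y_i)/D(y_i)\to\Xi$. Suppose that, for some $R$, we have $\nu_{y_i}(K_R)>0$ and $\nu_{y_i}(A)=O(\nu_{y_i}(K_R))$ for each compact $A$. Then $\Xi=\nabla\alpha(u)$ for some $u$.
\end{lemma}

\begin{proof}
As $\nabla\alpha(0)=0$, we may assume that $\Xi\neq0$. Write $D=D(y_i)$. Every word leading from $y_i$ to $K_R$ then has length at least $cD$.

At each state, fix a loop of zero displacement. By (H1), we can take it so long that deleting it from any word decreases the time by at least $1$. Insert the appropriate loop at any one position of any word leading from $y_i$ to $K_R$. This can be done in at least $cD\,\nu_{y_i}(K_R)$ ways, and the resulting words lead to a fixed compact set. There are $O(\nu_{y_i}(K_R))$ of these, so one of them arises in at least $c'D$ ways. This word contains the chosen loops at $c'D$ positions, and hence contains $\delta D$ disjoint copies, where $\delta>0$ is independent of $i$.

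Deleting these copies leaves a word with displacement $-k(y_i)$ and excess at most $(1-\delta)D+O(1)$. Apply~\eqref{eq:decay} with $\eta=0$ and let $i\to\infty$. We obtain $(1-\delta)\alpha(u)\ge u\cdot\Xi$ for every $u$. Hence $\alpha(u)-u\cdot\Xi\ge\delta\alpha(u)\to\infty$ as $|u|\to\infty$. At a minimum of this function, $\nabla\alpha(u)=\Xi$.
\end{proof}

\section{Generic points for abelian covers}
\label{sec:generic}

In this section, we formulate condition (G) and prove parts (a), (b) and (d) of Theorem~\ref{thm:main}.

\subsection{The tree of a horocycle and condition (G)}
\label{sec:G}

Let $x$ be noncuspidal. Choose upper half-plane coordinates in which $h_sx$ lifts to the upward vector at $s+i$, so that $\infty$ is not a vertex. A \emph{node} is a flag $w$ with $\infty\in I^-(w)$. Together with the horocycle $\R+i$, it defines a point of $Y$. Thus $t(w)=\log|I(w)|$, $\zeta(w)$, $D(w)$ and $\nu_w$ are defined. Set
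\[
N_L(w)=N(t(w)+L,\,k(w)).
\]
Children and twins of nodes are nodes. By (F1) and (F2), each node has a unique parent node, and if the intervals of two nodes have a common interior point, then one node is a descendant of the other.

For a compact interval $J\subset\R$, define measures on $Y$ and $X$ by
\[
\nu_J=\sum_{\text{nodes }w:\ I(w)\subset J}\delta_w, \qquad \fh_J(f)=\int_Jf(h_sx)\,ds.
\]
Then $\nu_J=\sum_{w\in\cC(J)}\nu_w$, where $\cC(J)$ is the set of maximal nodes with $I(w)\subset J$. Also, $x$ is generic for $m$ if and only if $\fh_{[0,S]}\Rightarrow m$. By Lemma~\ref{lem:transfer}, $\nu_{J_i}\Rightarrow\Lambda_u$ implies $\fh_{J_i}\Rightarrow m_u$.

Fix a node $w_0$ with $0$ in the interior of $I(w_0)$, and let $w_{n+1}$ be the parent of $w_n$. This sequence codes the geodesic ray of $x$. Let $\cF_n$ be the set of children of $w_{n+1}$ and $w_{n+1}^*$, ordered from left to right. A \emph{run at level $n$} consists of all members of $\cF_n$ from $w_n$ to some member $w\ge w_n$, inclusive. Call a node \emph{$L$-bad} if
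\[
D(w)\le L(1+|\zeta(w)|).
\]

\begin{description}
\item[(G) Bad nodes have small weight.] For all $L\ge1$ and $\eps>0$, every run $\cJ$ at a sufficiently high level satisfies
\begin{equation} \label{eq:G}
\sum_{w\in\cJ,\ \text{$w$ is $L$-bad}}N_L(w)\le\eps\sum_{w\in\cJ}N_0(w).
\end{equation}
\end{description}

\begin{lemma} \label{lem:cycle}
We have $D(w_n)\to\infty$, and $\zeta(w_n)/D(w_n)$ is bounded for large $n$. For large $L$, we have $N_L(w_n)\ge1$ for all $n$. Condition~\eqref{eq:cycle} is equivalent to $\zeta(w_n)/D(w_n)\to\nabla\alpha(u)$.
\end{lemma}

\begin{proof}
Here constants may depend on $x$. Corollary~\ref{cor:excess}(a) gives $D(w_n)\ge cn-C$, while $\zeta(w_{n+1})=\zeta(w_n)+O(1)$. This proves the first statement. Let $T_n=t(w_n)$. By~\eqref{eq:top}, $o_{w_n}$ is within bounded distance of $ie^{T_n}$. This proves the second statement, and with Corollary~\ref{cor:excess}(b) it gives
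\[
\zeta_{T_n}=\zeta(w_n)+O(1), \qquad D_{T_n}=D(w_n)+O(1).
\]
The points $o_{w_n}$ and $o_{w_{n+1}}$ lie within bounded distance of a horoball, based at the pivot of $w_{n+1}$, on which the lift of $\vartheta$ vanishes. By convexity, so does $ie^T$ for $T_n\le T\le T_{n+1}$. Hence $\zeta_T=\zeta(w_n)+O(1)$ in this range. Since $D_T$ is nondecreasing, $\zeta_T/D_T$ is within $o(1)$ of the segment joining $\zeta(w_n)/D(w_n)$ to $\zeta(w_{n+1})/D(w_{n+1})$.
\end{proof}

\begin{lemma} \label{lem:level}
For large $S$, let $n=n(S)$ be least such that $S\in I(w_{n+1})\cup I(w_{n+1}^*)$. Then $n(S)\to\infty$, and there is a node $w$ near $w_n$ with
\[
I(w)\subset[0,S]\subset I(w_{n+1})\cup I(w_{n+1}^*).
\]
\end{lemma}

\begin{proof}
Only the existence of $w$ needs an argument. If the pivot of $w_n$ is the right endpoint of $I(w_n)$, take $w=w_n^*$. Otherwise, $w_n1$ is the rightmost child of $w_n$, and its pivot is on the right. Take $w=w_n1$ if $w_{n-1}\neq w_n1$, and $w=w_{n-1}^*$ if $w_{n-1}=w_n1$. In each case, $I(w)\subset[0,S]$ by minimality of $n$.
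\end{proof}

\subsection{Equidistribution of arcs}

\begin{lemma} \label{lem:maximal}
For $0\le\eta\le\eta_0$, all nodes $w$ and all compact intervals $J$,
\[
\sum_{w'\in\cC(J\cap I(w))}\Theta_\eta(w')\ll\Theta_\eta(w).
\]
\end{lemma}

\begin{proof}
We may assume that $I(w)\not\subset J$. Each $w'$ in the sum is then a child of a node $w\bj$ whose interval contains an endpoint of $J$. There are at most four such words $\bj$ of each length. By Corollary~\ref{cor:excess}(c) with $\beta=\alpha-\eta$, followed by Corollary~\ref{cor:excess}(a) and~\eqref{eq:decay}, the children of $w\bj$ contribute $O(\Theta_\eta(w\bj))=O(e^{-c|\bj|}\Theta_\eta(w))$.
\end{proof}

\begin{prop} \label{prop:arcs}
Consider a sequence of intervals $J$ and nodes $w,w',w''$ with $I(w)\subset J\subset I(w')\cup I(w'')$, where $x$ may also vary. Suppose that $D(w)\sim D(w')\sim D(w'')\to\infty$, and that $\zeta/D\to\nabla\alpha(u)$ for each of the three nodes. Then $\nu_J\Rightarrow\Lambda_u$.
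\end{prop}

\begin{proof}
Since every node has infinitely many children, each member of $\cC(J)$ is a descendant of $w'$ or $w''$. Let $\beta=\alpha(u)-u\cdot\nabla\alpha(u)$. By Lemmas~\ref{lem:upper}(a) and~\ref{lem:maximal},
\[
\sum_{y\in\cC(J)}\nu_y^{U,\eps,b}(A)\ll\Theta_\eta(w')+\Theta_\eta(w'')=e^{(\beta-\eta+o(1))D(w)}.
\]
By Corollary~\ref{cor:count}(b) and Lemma~\ref{lem:lower}, $\nu_J(K_R)\gg N_0(w)\ge e^{(\beta-o(1))D(w)}$ for a suitable $R$. So (H4) holds, and Theorem~\ref{thm:abstract} applies.
\end{proof}

\begin{pfof}{Theorem~\ref{thm:main}(b)}
By Lemma~\ref{lem:cycle}, $\zeta(w_n)/D(w_n)\to\nabla\alpha(u)\neq0$. Since $\zeta(w_{n+1})=\zeta(w_n)+O(1)$, it follows that $D(w_{n+1})\sim D(w_n)$. Now combine Lemma~\ref{lem:level}, Proposition~\ref{prop:arcs} and Lemma~\ref{lem:transfer}(a).
\end{pfof}

\begin{pfof}{Theorem~\ref{thm:main}(a)}
Suppose that $x$ is generic for $m$. The intervals of $w_n^*$ and $(w_n1)^*$ are adjacent to $I(w_n)$ on opposite sides. Let $w_n^+$ be the node on the right, let $S_n$ be the right endpoint of $I(w_n^+)$, and set $J_n=[0,S_n]$. Then $w_n^+$ is near $w_n$, and
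\[
I(w_n^+)\subset J_n\subset I(w_n)\cup I(w_n^+).
\]
By genericity and Lemma~\ref{lem:transfer}(c), there is a compact $A_0\subset Y$ such that $\nu_{J_n}(A)\ll\nu_{J_n}(A_0)+1$ for each compact $A$. By Corollary~\ref{cor:count} and Lemma~\ref{lem:cycle}, there are $L$ and $R$, independent of $A$, such that
\[
\nu_{w_n^+}(A)\ll\nu_{w_n}(A_0)+\nu_{w_n^+}(A_0)+1\ll N_L(w_n^+)\ll\nu_{w_n^+}(K_R).
\]
So by Lemma~\ref{lem:converse}, every limit point of the bounded sequence $\zeta(w_n)/D(w_n)$ has the form $\nabla\alpha(u)$. Along the corresponding subsequence, Proposition~\ref{prop:arcs} gives $\fh_{J_n}\Rightarrow m_u$. Hence $m$ is a multiple of $m_u$. This determines $u$, so the limit point is unique, and~\eqref{eq:cycle} follows from Lemma~\ref{lem:cycle}.
\end{pfof}

\subsection{Generic points for the volume}

Theorem~\ref{thm:main}(d) is the combination of the next two propositions.

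\begin{prop}
If {\rm(G)} holds, then $x$ is generic for $m_0$.
\end{prop}

\begin{proof}
Take $\cJ=\{w_n\}$ and $\eps=\frac12$ in~\eqref{eq:G}. Since $N_L(w_n)\ge1$ for large $L$, the node $w_n$ is eventually not $L$-bad. So $\zeta(w_n)=o(D(w_n))$, and $N_0(w_n)\to\infty$ by Lemma~\ref{lem:lower}.

By continuity, it suffices to let $S\to\infty$ through points that are not vertices. Let $J=[0,S]$, and let $\cJ$ be the run at level $n=n(S)$ whose last member contains $S$. Write $\Sigma=\sum_{w\in\cJ}N_0(w)>0$. The interval of every member of $\cJ$, other than the first and the last, lies in $J$. The first member is near a node whose interval lies in $J$, by Lemma~\ref{lem:level}, and the last member is near its predecessor. So Corollary~\ref{cor:count}(b) gives $\Sigma\ll\nu_J(K_R)$ for a fixed $R$.

We verify (H4) with $u=0$. Fix $U,\eps,b,A$. Each node in $\cC(J)$ descends from some $w\in\cJ$. The descendants of $w$ contribute $O(e^{(1-\eta)D(w)})$ to the sum in (H4), by Lemmas~\ref{lem:upper}(a) and~\ref{lem:maximal}. For large $L$, their contribution is also $O(N_L(w))$, by Corollary~\ref{cor:count}(a). Given $\delta>0$, Lemma~\ref{lem:lower} lets us increase $L$ so that $e^{(1-\eta)D(w)}\le\delta N_0(w)$ whenever $w$ is not $L$-bad. Use the first bound for these nodes, and the second bound together with (G) for the $L$-bad nodes. The total is at most $(C\delta+o(1))\Sigma$, where $C$ is independent of $\delta$. This proves (H4). Now apply Theorem~\ref{thm:abstract} and Lemma~\ref{lem:transfer}(a).
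\end{proof}

\begin{prop}
If $x$ is generic for $m_0$, then {\rm(G)} holds.
\end{prop}

\begin{proof}
Suppose that~\eqref{eq:G} fails for fixed $L$ and $\eps$, and for runs $\cJ_i$ at levels $n_i\to\infty$. Let $J_i$ be the interval from $0$ to the right endpoint of the last member of $\cJ_i$. By Lemma~\ref{lem:transfer}(b), $\nu_{J_i}/c_i\to\Lambda_0$ for some $c_i>0$. Let $\mathcal B_i$ be the set of $L$-bad members of $\cJ_i$. By Theorem~\ref{thm:main}(a), $w_{n_i}\notin\mathcal B_i$ for large $i$, so $\sum_{w\in\mathcal B_i}\nu_w\le\nu_{J_i}$. By Corollary~\ref{cor:count}, there is $R$ such that, for large $i$,
\begin{equation} \label{eq:mass}
c_i\ll\nu_{J_i}(Z\times[C,C+1]\times\{0\})\ll\sum_{w\in\cJ_i}N_0(w)\ll\sum_{w\in\mathcal B_i}\nu_w(K_R).
\end{equation}

The vertices form a countable subset of $Z$. So there is a lower semicontinuous function $\Psi_0:Z\to[1,\infty]$, infinite at every vertex, such that
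\[
\Psi(z,t,k)=\Psi_0(z)\,e^{-t^2}(1+|k|)^{-d-1}
\]
satisfies $\Lambda_0(\Psi)<\infty$. On the other hand, $\Lambda_u(\Psi)=\infty$ for $u\neq0$, because $\Lambda_u$ grows exponentially in $k$.

Take nonnegative $\Phi_l\in C_c(Y)$ increasing to $\Psi$, and let $l_i\to\infty$ so slowly that $\nu_{J_i}(\Phi_{l_i})\ll c_i$. Comparing with~\eqref{eq:mass}, we find nodes $y_i\in\mathcal B_i$ such that
\[
b_i=\nu_{y_i}(K_R)>0, \qquad \nu_{y_i}(\Phi_{l_i})\ll b_i.
\]
On any compact set, some $\Phi_l$ is bounded away from zero. So the measures $\nu_{y_i}/b_i$ are locally bounded, and along a subsequence they converge to a measure $\nu$ with
\begin{equation} \label{eq:nu}
\nu(K_R)\ge1, \qquad \nu(\Psi)<\infty.
\end{equation}
By Corollary~\ref{cor:excess}(a), the words leading from $y_i$ to $K_R$ have length $O(1+|D(y_i)|)$. After passing to a further subsequence, there are two cases.

Suppose first that $D(y_i)\to\infty$. Then $\zeta(y_i)/D(y_i)$ is bounded, and we may assume that it converges. The limit has norm at least $1/L$ because $y_i$ is $L$-bad. By Lemma~\ref{lem:converse}, it equals $\nabla\alpha(u)$ with $u\neq0$. By Proposition~\ref{prop:arcs}, $\nu$ is a positive multiple of $\Lambda_u$. This contradicts~\eqref{eq:nu}.

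Suppose instead that $D(y_i)$ is bounded. Take any descendants of the $y_i$ that lie in $K_R$. They are reached from $w_{n_i+1}$ or its twin by words of bounded length whose times tend to infinity. Along a subsequence, these words end with a digit tending to infinity followed by a fixed word. By (F1), the $Z$-coordinates then accumulate only at vertices. So $\nu$ gives mass at least $1$ to the set where $z$ is a vertex, and this again contradicts~\eqref{eq:nu}.
\end{proof}

\section{Applications to the Dani--Smillie property}
\label{sec:app}

We now prove Theorem~\ref{thm:main}(c) by examining condition (G), and deduce Theorem~\ref{thm:DS}. Index $\cF_n$ by the nonzero integers, setting $w[j]=w_{n+1}j$ and $w[-j]=w_{n+1}^*j$ for $j\ge1$. Let $\xi$, $v$ and $r$ be the data of $w_{n+1}$. Its twin has cusp class $-v$, so~\eqref{eq:child} gives
\begin{equation} \label{eq:fan}
\begin{split}
D(w[j])&=t(w_{n+1})-2\log|j|-\rho(\xi+jv/r)+O(1),\\
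\zeta(w[j])&=\zeta(w_n)+O(1).
\end{split}
\end{equation}
Write $w_n=w[a]$. In a run, the index starts at $a$ and either decreases towards $1$ or increases, possibly passing from $+\infty$ to $-\infty$.

\subsection{Independent cusp lines}

\begin{prop} \label{prop:indep}
If there are exactly $p$ cusp lines and $\zeta(w_n)=o(D(w_n))$, then {\rm(G)} holds.
\end{prop}

\begin{proof}
All bases in $V$ agree up to rescaling. So if $v\neq0$, there is $j_0\in\R$ such that $\rho(\xi+jv/r)={\rm const}+2\log(1+|j-j_0|)+O(1)$. Set
\[
\delta_j=1+\min\{|j|,|j-j_0|\}, \qquad F(\delta)=\delta(\delta+|j_0|).
\]
If $v=0$, take $j_0=0$ and $F(\delta)=\delta$ instead. In both cases, writing $D=D(w_n)$, equation~\eqref{eq:fan} becomes
\[
D(w[j])=D-2\log\big(F(\delta_j)/F(\delta_a)\big)+O(1).
\]
Fix $L$. The members with $|j-a|\le\delta_a/2$ have excess $D+O(1)$, so for large $n$ they are not $L$-bad. If a run $\cJ$ has no other members, the left side of~\eqref{eq:G} vanishes. Otherwise, $\cJ$ contains at least $\delta_a/2$ of them, and Lemma~\ref{lem:lower} gives
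\[
\sum_{w\in\cJ}N_0(w)\ge\delta_a\,e^{D-o(D)}.
\]
If $N_L(w[j])\neq0$, then $D(w[j])\ge-L-C$ by Corollary~\ref{cor:excess}(b). As $F(\delta)/\delta$ is nondecreasing, this forces $\delta_j\ll\delta_ae^{D/2}$, which leaves $O(\delta_ae^{D/2})$ values of $j$. By Lemma~\ref{lem:upper}(b), each $L$-bad member has $N_L(w)\le e^{o(D)}$. So the left side of~\eqref{eq:G} is at most $\delta_ae^{D/2+o(D)}$.
\end{proof}

\begin{rmk} \label{rmk:slow}
On any cover, (G) holds if $\zeta(w_n)=o(D(w_n))$ and $\limsup_nD(w_{n+1})/D(w_n)<2$. Indeed, by Corollary~\ref{cor:excess}(b,c), only $O(e^{\beta D(w_{n+1})})$ members of $\cF_n$ have $N_L\neq0$, for any $\beta>\frac12$. Each $L$-bad member has weight at most $e^{o(D(w_n))}$, whereas $N_0(w_n)\ge e^{(1-o(1))D(w_n)}$.
\end{rmk}

\subsection{Dependent cusp lines}

When the cusp lines are dependent, the function $j\mapsto\rho(\xi+jv/r)$ can have two widely separated minima. We use this to produce long runs of bad nodes.

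\begin{prop} \label{prop:dep}
If there are more than $p$ cusp lines, then there is a noncuspidal $x$ for which $\zeta(w_n)$ is bounded and {\rm(G)} fails.
\end{prop}

\begin{proof}
Some $v\in V$ lies in the span of the cusp classes not proportional to it. Choose a state $\sigma$ with $v_\sigma=\pm v$ whose nodes have their pivot on the left, and rename $v=v_\sigma$, $r=r_\sigma$. Take a basis $B\ni v$. Some $v'\in V$ not proportional to $v$ has nonzero $v$-coordinate in $B$. Its $v$-coordinate vanishes in any basis containing both $v$ and $v'$. So the linear functionals $\xi\mapsto\xi_v^B$, for $B\ni v$, are not all equal.

Choose $\xi_0\in\Q^p$ such that the numbers $s_B=-(\xi_0)_v^B$, for $B\ni v$, are not all equal, and such that all other coordinates of $\xi_0$ in these bases are nonzero. After adding a rational multiple of $v$ and clearing denominators, we may assume that $\xi_0\in\Z^p$ and that two consecutive values of $s_B$ are $0$ and an integer $b>0$. For an integer $Q\ge1$, set $a=1+bQr$. By Lemma~\ref{lem:rho}(c), for $1\le j\le a$,
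\begin{equation} \label{eq:wells}
\rho(Q\xi_0+jv/r)=2(p-1)\log Q+2\log(1+\min\{j,a-j\})+O(1).
\end{equation}

We build a chain of ancestors of $w_0=w_\sigma$ in stages. Suppose that the current top flag $\bar w$ has state $\sigma$ and $\zeta(\bar w)=0$, and choose a large $Q$. The next top flag $w$ has state $\sigma$ and $k(w)=(Q\xi_0,0)$. It is joined to $\bar w$ by the digit $a$, followed by a word with the required final state and displacement. The $\Z^q$-component of this displacement is bounded. So by Corollary~\ref{cor:excess}(b) and Lemma~\ref{lem:words}, we can choose the word to have excess at most $C$. By Corollary~\ref{cor:excess}(a), its length is bounded. Hence $\zeta$ is bounded along the whole chain.

By (F2), the chain is the sequence $(w_n)$ of a noncuspidal vector $x$, which we normalise so that $t(w_0)=0$. Consider one stage, and let $\Delta=D(wa)$. Then
\[
D(\bar w)-C\le\Delta\le t(\bar w)+\rho(k(\bar w))+C.
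\]
So $|\Delta|\le A$, where $A$ depends only on the earlier stages. By~\eqref{eq:fan} and~\eqref{eq:wells},
\[
D(wj)=\Delta+2\log(a/j)-2\log(1+\min\{j,a-j\})+O(1),
\]
with an error term independent of the stage. Let $j_*=\lceil e^{\Delta/4}a^{1/2}\rceil$. For large $Q$, we have $2j_*\le a/2$ and
\[
D(wj)=\begin{cases}4\log(j_*/j)+O(1), & j_*\le j\le a/2,\\
\Delta-2\log(1+a-j)+O(1), & a/2<j\le a.\end{cases}
\]

Since the pivot of $w$ is on the left, $\cJ=\{wj:j_*\le j\le a\}$ is a run. Take $L$ large, independent of the stage. All members with $j\le a/2$ are $L$-bad, and those with $j\le2j_*$ have $N_L\ge1$ by Corollary~\ref{cor:excess}(b). So the left side of~\eqref{eq:G} is at least $j_*$. The members that are not $L$-bad satisfy $a-j\ll e^{A/2}$. By Lemma~\ref{lem:upper}(b), their total $N_0$-weight is $O(e^{3A})$, which is less than $j_*$ if $Q$ was chosen large enough in terms of $A$. Then~\eqref{eq:G} fails with $\eps=\frac12$ at every stage.
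\end{proof}

Theorem~\ref{thm:main}(c) follows from Propositions~\ref{prop:indep} and~\ref{prop:dep}, together with Lemma~\ref{lem:cycle} and parts (a) and (d).

\begin{pfof}{Theorem~\ref{thm:DS}}
If $q=0$, then~\eqref{eq:cycle} is vacuous and the result is Theorem~\ref{thm:main}(c). If $q\ge1$, let $x$ project to a closed geodesic of $M_0$ whose class has $\zeta\neq0$. Then $x$ is noncuspidal, $|\zeta_T|$ grows linearly and $D_T\le T$. By Theorem~\ref{thm:main}(a), $x$ is not generic for the volume.
\end{pfof}

\appendix

\section{From renewal measures to orbit integrals}
\label{app:transfer}

\begin{lemma} \label{lem:transfer}
\begin{itemize}
\item[(a)] If $\nu_{J_i}\Rightarrow\Lambda_u$, then $\fh_{J_i}\Rightarrow m_u$. Here $x$ may depend on $i$.
\item[(b)] If $x$ is generic for $m_0$, then $\nu_{[0,S]}\Rightarrow\Lambda_0$.
\item[(c)] For each compact $A\subset Y$, there is a compact $A'\subset X$ such that $\nu_J(A)\ll\fh_J(A')+1$. For each compact $A'\subset X$, there is a compact $A\subset Y$ such that $\fh_J(A')\ll\nu_J(A)+1$.
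\end{itemize}
\end{lemma}

\begin{proof}
Fix a flag $\hat w$ and $0\le F\in C_c(T^1\HH)$, and let $f=\sum_{\gamma\in\Gamma}F\circ\gamma\in C_c(X)$. Define $\Phi\in C_c(Y)$ as follows: at the class of $(\hat w,H)$ it is the integral of $F$ along $H$, and at all other points it is zero. We claim that
\begin{equation} \label{eq:transfer}
\nu_J(\Phi)\le\fh_J(f)+O(1)
\end{equation}
uniformly in $x$ and $J$, with equality up to $O(1)$ if all vectors in the support of $F$ point into $I^-(\hat w)$.

To see this, let $\tilde x$ be the upward vector at $i$. Consider a node $w=\gamma\hat w$ with $\gamma\in\Gamma$ and $\Phi(w)\neq0$. It contributes $\int_JF(\gamma^{-1}h_s\tilde x)\,ds$ to $\fh_J(f)$. To $\nu_J(\Phi)$ it contributes the same integral over $\R$ if $I(w)\subset J$, and nothing otherwise. By~\eqref{eq:top}, both $I(w)$ and the support of the integrand lie in the interval $\{s:d(s+i,o_w)\le C\}$. So the two contributions agree unless this interval contains an endpoint of $J$. By discreteness, that happens for $O(1)$ nodes. Under the support condition, elements $\gamma$ for which $\gamma\hat w$ is not a node contribute nothing. This proves the claim.

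The interiors of the arcs $I^-(\hat w)$ cover $\partial\HH$. By a partition of unity, each $f\in C_c(X)$ therefore has a $\Phi_f\in C_c(Y)$ with
\begin{equation} \label{eq:Phif}
\fh_J(f)=\nu_J(\Phi_f)+O(1).
\end{equation}
Conversely, every nonnegative compactly supported continuous function on the space of horocycles is obtained by integrating some $F$, whose support projects into the support of the given function. Part (c) follows from~\eqref{eq:transfer} and~\eqref{eq:Phif}.

Suppose that $\nu_{J_i}/c_i\to\Lambda_u$. The $\nu_{J_i}$ are integer-valued and $\Lambda_u$ has no atoms, so $c_i\to\infty$. By~\eqref{eq:Phif}, $\fh_{J_i}/c_i$ converges to the Radon measure $m_u'(f)=\Lambda_u(\Phi_f)$, which is nonzero and invariant under $h_s$. Locally, the lift of $m_u'$ is the product of $\Lambda_u$ and arc length. So it gives no mass to cuspidal vectors, and it scales by $e^{\langle u,k\rangle}$ under deck transformations. By the classification in~\cite{LS07}, it is a mixture of the measures $m_{u'}$. The scaling says that a Laplace transform in $u'$ equals the pure exponential $e^{\langle u,k\rangle}$, so the mixture is concentrated at $u'=u$. This proves (a).

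Finally, let $u=0$. By (F2), passing to the next flag of a geodesic is invertible, and it preserves the measure $(s^+-s^-)^{-2}ds^-ds^+$. Together with~\eqref{eq:length}, this shows that $\lambda$ has density proportional to $\int_{I(w_\sigma)}(s-z)^{-2}ds$ on $Z_\sigma$. Using~\eqref{eq:length} again, $\Lambda_0$ is a constant multiple of the invariant measure $\delta^{-2}dz\,d\delta$ on horocycles, restricted to those centred in the arcs $I^-$.

Let $0\le\Phi\in C_c(Y)$ be supported on the classes of pairs $(\hat w,H)$ for one flag $\hat w$. Extend $\Phi$ by zero to all horocycles. It can be approximated from above and from below, in $L^1$ of the invariant measure, by nonnegative compactly supported continuous functions. By~\eqref{eq:transfer}, we obtain $f^\pm\in C_c(X)$ with
\[
\fh_J(f^-)-O(1)\le\nu_J(\Phi)\le\fh_J(f^+)+O(1),
\]
where $m_0(f^\pm)$ are arbitrarily close to $\Lambda_0(\Phi)$ for a fixed normalisation of $m_0$. If $\fh_{[0,S]}/c_S\to m_0$, then $c_S\to\infty$, since $\fh_{[0,1]}$ is singular with respect to $m_0$. Hence $\nu_{[0,S]}(\Phi)/c_S\to\Lambda_0(\Phi)$, which proves (b).
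\end{proof}

\end{document}
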